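\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\ff}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}

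\title{Homology growth of lattices below the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau proved that the mod $p$ and torsion homology growth of an arithmetic lattice vanish in degrees below its rational rank. We prove vanishing below the real (or $p$-adic) rank for every lattice, cocompact or not, in a simple group of type $B$, $C$, $G_2$, $F_4$, $E_7$ or $E_8$, and in most real orthogonal groups of type $D$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group of type $FP_\infty$. A sequence $(\Gamma_n)$ of finite index subgroups is a \emph{Farber sequence} if, for each $\gamma \ne 1$, the proportion of cosets in $\Gamma_n\backslash\Gamma$ fixed by $\gamma$ tends to zero. The basic example is a chain of normal subgroups with trivial intersection. Given such a sequence and a field $\ff$, the \emph{homology growth} and the \emph{torsion growth} in degree $j$ are
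$$
\beta_j(\ff)=\limsup_{n}\frac{b_j(\Gamma_n,\ff)}{[\Gamma:\Gamma_n]}
\qquad\text{and}\qquad
\tau_j=\limsup_{n}\frac{\log|H_j(\Gamma_n,\zz)_{\tors}|}{[\Gamma:\Gamma_n]}.
$$
We say that $\Gamma$ has \emph{no growth below degree $r$} if both numbers vanish for every $j<r$, every field and every Farber sequence.

Now let $\Gamma$ be a lattice in a simple Lie group. The numbers $\beta_j(\qq)$ are then $L^2$-Betti numbers, and they are known. Much less is known about $\beta_j(\ff_p)$ and $\tau_j$. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{abfg} showed that an arithmetic lattice has no growth below its rational rank. Their proof runs on unipotent subgroups, and it says nothing about cocompact lattices, whose rational rank is zero. This leaves open the problem of whether the rational rank can be replaced by the real rank. We solve it for all lattices in the simple groups whose Dynkin diagram has no symmetries, and in most of the remaining real orthogonal groups. The proof works equally well over $p$-adic fields, where it determines the growth in every degree.

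\begin{Theorem}\label{t:main}
Let $k_0$ be a local field of characteristic zero, and let $\bG$ be an absolutely simple adjoint $k_0$-group of $k_0$-rank $r\ge 2$. Assume that $\bG$ has type $B_\ell$, $C_\ell$, $G_2$, $F_4$, $E_7$ or $E_8$, or that it is the adjoint orthogonal group of a quadratic form of dimension $2\ell\ge 10$ and Witt index at most $\ell-2$. Let $\Gamma$ be any lattice in $\bG(k_0)$. Then
\begin{enumerate}
\item $\Gamma$ has no growth below degree $r$.
\item If $k_0$ is non-archimedean and $\Gamma$ is torsion-free, then for every Farber sequence and every field $\ff$ we have $\tau_j=0$ for all $j$, $\beta_j(\ff)=0$ for $j\ne r$, and $\beta_r(\ff)=|\chi(\Gamma)|$.
\end{enumerate}
\end{Theorem}

The Lie groups covered include, up to local isomorphism, $\Sp_{2\ell}(\rr)$, $\Sp_{2\ell}(\cc)$, $\Sp(p,q)$, $\SO_{2\ell+1}(\cc)$, and $\SO(p,q)$ when $p+q$ is odd or when $p+q\ge 10$ and $|p-q|\ge 4$. For a lattice in a connected, center-free simple Lie group of higher rank, every sequence of subgroups whose index tends to infinity is Farber \cite{seven, agn}.

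For cocompact lattices, the earlier results of this kind concern degree one. Ab\'ert, Gelander and Nikolov \cite{agn} proved that $\beta_1(\ff)$ and $\tau_1$ vanish for right-angled lattices, and they constructed cocompact examples. Fr\k{a}czyk \cite{fr} proved that $\beta_1(\ff_2)$ vanishes in higher rank, and Fr\k{a}czyk, Mellick and Wilkens \cite{fmw} obtained the same for every field from their theorem on fixed price. For cocompact lattices in simple groups, we know of no previous result on $\beta_j(\ff_p)$ or $\tau_j$ along all Farber sequences when $2\le j<r$. Part (1) agrees with the expectation of Bergeron and Venkatesh \cite{bv} that exponential torsion growth is confined to the middle degree. Part (2) is an asymptotic form, valid in every characteristic, of Garland's vanishing theorem \cite{garland}.

We deduce Theorem \ref{t:main} from the following statement, which has no restriction on the type.

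\begin{Theorem}\label{t:arithmetic}
Let $\bG$ be a connected semisimple group over a number field $k$, let $S$ be a finite set of places containing the archimedean ones, and let $\Gamma<\bG(k)$ be an $S$-arithmetic subgroup. Then $\Gamma$ has no growth below degree $r$ in each of the following cases.
\begin{enumerate}
\item $r=\rank_K\bG$, where $K/k$ is a quadratic extension in which some place of $S$ splits.
\item $r=2\rank_k\bG$, and $|S|\ge 2$.
\end{enumerate}
\end{Theorem}

\begin{Example}
Let $k=\qq(\sqrt2)$ and $K=\qq(\sqrt[4]{2})$, and let $\Gamma<\SL_\ell(\OO_K)$ be the subgroup preserving the hermitian form $\sum x_i\bar x_i$. This is a cocompact lattice in $\SL_\ell(\rr)$. Its algebraic group becomes $\SL_\ell$ over $K$, so $\Gamma$ has no growth below the real rank $\ell-1$. The mechanism can be seen by hand. The form is anisotropic, so a proper subspace $0\ne W\subset K^\ell$ gives a splitting $K^\ell=W\oplus W^\perp$. Let $u\in\OO_K$ be a unit of infinite order with $u\bar u=1$, and act by $u^{\dim W^\perp}$ on $W$ and by $u^{-\dim W}$ on $W^\perp$. A power of this map lies in $\Gamma$, and it is central in the stabilizer of any flag containing $W$.

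In the same way, $K=\qq(i)$ gives cocompact lattices in $\SL_\ell(\qq_p)$, for $p\equiv 1\bmod 4$, with no growth below degree $\ell-1$. Case (2) shows that $\SL_\ell(\zz[\sqrt2])$ and $\SL_\ell(\zz[1/p])$ have no growth below degree $2\ell-2$. This is the total rank of the ambient group, and twice the rational rank.
\end{Example}

Our results do not cover every higher rank lattice. In types $A$, $D_4$ and $E_6$, and for irreducible lattices in products, we only have Theorem \ref{t:arithmetic}. It gives nothing for $\SL_1$ of a division algebra of odd degree. For the groups of type $D_\ell$, $\ell\ge5$, that are missing from Theorem \ref{t:main}, we lose at most two degrees.

The model for the proof is the treatment of right-angled Artin groups by Haulmark and Schreve \cite{hs}. They write a classifying space as the union of a \emph{toral subcomplex}, made of tori lying over a flag complex $L$, and the cone on $L$. By a computation of Avramidi, Okun and Schreve \cite{aos}, the tori contribute nothing to homology growth, and so the growth vanishes wherever the homology of $L$ does. We find a decomposition of the same kind for arithmetic groups. It is convenient to test it against the following coefficients.

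\begin{definition}
A $\zz\Gamma$-module $V$ is \emph{generic} if $1-\gamma$ acts bijectively on $V$ for every $\gamma\in\Gamma$ of infinite order.
\end{definition}

The role of $L$ is played by the Tits building of $\bG$ over $K$. The lattice acts on this building even if $\bG$ has no proper parabolic subgroups over $k$. A parabolic subgroup meets its Galois conjugate in a group with either a nontrivial unipotent radical or a nontrivial central torus, and Dirichlet's unit theorem supplies integral points of infinite order in that torus. It follows that the part of $B\Gamma$ lying over $L$ has no homology with generic coefficients. As $L$ is $(r-2)$-connected, $\Gamma$ has none below degree $r$. We then turn this into bounds for finite index subgroups. Finally, a Hasse principle lets us choose $K$ so that the $K$-rank equals the real or $p$-adic rank.

The use of highly connected complexes whose stabilizers have infinite abelian normal subgroups is also the principle of \cite{abfg}, where it is applied to the building over $k$. Their rebuilding theorem assumes finitely many orbits of low dimensional cells, which need not hold here, so we give a direct argument in Section \ref{s:growth}. Pairing a parabolic subgroup with its conjugate over a quadratic extension is a classical device in the theory of algebraic groups; see Weisfeiler \cite{weis}.

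\section{Toral subcomplexes of arithmetic groups}\label{s:toral}

Let $\bG$, $k$, $S$, $\Gamma$ and $r$ be as in Theorem \ref{t:arithmetic}, and assume $r\ge1$. Fix a $k$-embedding $\bG\subset\GL_m$, so that $\Gamma$ is commensurable with $\bG(k)\cap\GL_m(\OO_S)$, where $\OO_S$ is the ring of $S$-integers. In case (1), a bar denotes the action of the nontrivial automorphism of $K/k$. In case (2), we put $K=k$.

Recall that the Tits building of $\bG$ over $K$ has a simplex for each proper parabolic $K$-subgroup $\bP$. The stabilizer of this simplex in $\bG(K)$ is $\bP(K)$, which fixes it pointwise. By the Solomon--Tits theorem, the building is homotopy equivalent to a wedge of spheres of dimension $\rank_K\bG-1$ \cite{ab}. In case (1), let $L$ be this building. In case (2), let $L$ be the join of two copies of it. In both cases $\Gamma$ acts on $L$, and $L$ is homotopy equivalent to a wedge of $(r-1)$-spheres.

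A simplex $\sigma$ of $L$ determines two parabolic $K$-subgroups $\bP$ and $\bQ$, with $\bP$ proper. In case (1), $\bP$ corresponds to $\sigma$ and $\bQ=\bar\bP$. In case (2), they correspond to the two join factors of $\sigma$, with $\bQ=\bG$ if one factor is empty. The group $\bH=\bP\cap\bQ$ is defined over $k$, and the stabilizer of $\sigma$ is
$$\Gamma_\sigma=\Gamma\cap\bH(k).$$
It fixes $\sigma$ pointwise.

We need two standard facts \cite[\S14, \S20, \S21]{borel}. First, the intersection of two parabolic $K$-subgroups is connected and contains a maximal $K$-split torus $\mathbf A$ of $\bG$. Second, a parabolic $K$-subgroup containing $\mathbf A$ has the form $\bP(\lambda)$ for a cocharacter $\lambda$ of $\mathbf A$. Here $\bP(\lambda)$ is the connected subgroup whose Lie algebra is the sum of the non-negative weight spaces of $\lambda$.

\begin{Lemma}\label{l:stabilizer}
For every simplex $\sigma$ of $L$, the group $\Gamma_\sigma$ has an abelian normal subgroup that contains an element of infinite order.
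\end{Lemma}

\begin{proof}
First, suppose that the unipotent radical of $\bH$ is nontrivial, and let $\mathbf Z$ be its center. This is a nontrivial commutative unipotent $k$-group, normal in $\bH$. If $x\ne0$ is a $k$-point of its Lie algebra, then $\exp(ax)$ has infinite order and lies in $\Gamma$ for every sufficiently divisible integer $a>0$. So $\Gamma\cap\mathbf Z(k)$ is the required subgroup.

Now suppose that $\bH$ is reductive. Choose $\mathbf A\subset\bH$ as above, and write $\bP=\bP(\lambda)$. The cocharacter $\lambda$ is defined over $K$, and it is nontrivial because $\bP$ is proper. Its weights on the Lie algebra of $\bH$ are non-negative, since $\bH\subset\bP$. They are also symmetric about zero, since $\bH$ is reductive and contains the image of $\lambda$. Hence they all vanish, and $\lambda$ is central in the connected group $\bH$.

We claim that there are a nontrivial central cocharacter $\nu$ of $\bH$ defined over $K$, and a unit $u$ of infinite order in the ring $\OO_{K,S}$ of integers of $K$ away from the places above $S$, such that $\nu(u)\in\bH(k)$. In case (2) we take $\nu=\lambda$, and $u$ exists because $\OO_S^\times$ has rank $|S|-1\ge1$.

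In case (1), the conjugate $\bar\lambda$ is another central cocharacter of $\bH$. If $\bar\lambda=\lambda$, then $\bar\bP=\bP(\bar\lambda)=\bP$, and so $\bH=\bP$. This is impossible, because a proper parabolic subgroup is not reductive. Therefore $\nu=\lambda\bar\lambda^{-1}$ is nontrivial, and $\bar\nu=\nu^{-1}$. Some place of $S$ splits, so $K$ has more than $|S|$ places above $S$. By Dirichlet's theorem, $\OO_{K,S}^\times$ has larger rank than $\OO_S^\times$. The kernel of the norm therefore contains a unit $u$ of infinite order, and
$$\overline{\nu(u)}=\bar\nu(\bar u)=\nu(u^{-1})^{-1}=\nu(u).$$
This proves the claim.

The element $\nu(u)$ has infinite order, since $\nu$ has finite kernel. The entries of the matrix $\nu(t)$ are Laurent polynomials over $K$, and $\nu(1)$ is the identity. So there is an integer $a>0$ such that $\nu(t)$ has entries in $\OO_{K,S}$ for every unit $t\equiv1\bmod a\OO_{K,S}$. Some positive power of $u$ satisfies this congruence, as does its inverse. Hence a power of $\nu(u)$ lies in $\GL_m(\OO_S)$, and a further power lies in $\Gamma$. This last power generates an infinite central subgroup of $\Gamma_\sigma$.
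\end{proof}

The Borel construction $X=E\Gamma\times_\Gamma\Cone(L)$ is a model for $B\Gamma$. Following \cite{hs}, we call
$$Y=E\Gamma\times_\Gamma L\subset X$$
its \emph{toral subcomplex}. It is assembled from the spaces $\sigma\times B\Gamma_\sigma$. These need not be tori, but by Lemma \ref{l:stabilizer} they behave like tori with respect to generic coefficients. Let $\St$ be the reduced homology of $L$ in degree $r-1$. It is a $\Gamma$-module, and it is free as an abelian group.

\begin{Lemma}\label{l:toral}
If $V$ is generic, then $H_*(Y,V)=0$ and $H_j(\Gamma,V)\cong H_{j-r}(\Gamma,\St\otimes V)$. In particular, $H_j(\Gamma,V)=0$ for $j<r$.
\end{Lemma}

\begin{proof}
Let $A$ be an abelian normal subgroup of $\Gamma_\sigma$ containing an element $\gamma$ of infinite order. Multiplication by $1-\gamma$ is an automorphism of the $A$-module $V$, and it induces the zero map on $H_*(A,V)$. So $H_*(A,V)=0$, and the Hochschild--Serre spectral sequence gives $H_*(\Gamma_\sigma,V)=0$.

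There is a spectral sequence converging to $H_*(Y,V)$ whose first page is the direct sum of the groups $H_*(\Gamma_\sigma,V)$ over the orbits of simplices \cite[VII.7]{brown}. Therefore $H_*(Y,V)=0$, and $H_j(\Gamma,V)\cong H_j(X,Y;V)$. The integral homology of the pair $(\Cone(L),L)$ is the free abelian group $\St$, concentrated in degree $r$. So the spectral sequence of the fibration $(X,Y)\to B\Gamma$ has a single row, and it identifies $H_j(X,Y;V)$ with $H_{j-r}(\Gamma,\St\otimes V)$.
\end{proof}

\section{Homology growth}\label{s:growth}

\subsection{Vanishing of growth for arithmetic groups}

We first show that vanishing with generic coefficients controls all finite index subgroups at once. The idea of cutting the cycles of a permutation into long segments comes from \cite{agn, abfg}, and the determinant estimate at the end is a variant of Gabber's lemma \cite{soule}.

\begin{Theorem}\label{t:bound}
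Let $\Gamma$ be a group of type $FP_\infty$, and let $r\ge1$. Suppose that $H_j(\Gamma,V)=0$ for all $j<r$ and all generic $V$. Then there are a constant $C$ and a nonempty finite set $\Sigma\subset\Gamma$ of elements of infinite order with the following property. Let $\Gamma'<\Gamma$ have finite index $N$, and let $c$ be the total number of cycles of the elements of $\Sigma$ on $\Gamma'\backslash\Gamma$. Then for all $j<r$ and all fields $\ff$,
$$
b_j(\Gamma',\ff)\le Cc\qquad\text{and}\qquad
\log|H_j(\Gamma',\zz)_{\tors}|\le Cc\log(2+N/c).
$$
In particular, $\Gamma$ has no growth below degree $r$.
\end{Theorem}

\begin{proof}
Let $R$ be the ring freely generated by $\zz\Gamma$ and a symbol $u_\gamma$ for each $\gamma$ of infinite order. Let $I\subset R$ be the two-sided ideal generated by the elements
\begin{equation}\label{e:relators}
1-u_\gamma(1-\gamma)\qquad\text{and}\qquad 1-(1-\gamma)u_\gamma.
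\end{equation}
Then $\Lambda=R/I$ is a generic right $\zz\Gamma$-module.

Choose a resolution of $\zz$ by finitely generated free left $\zz\Gamma$-modules. We write their elements as row vectors, so that the boundary map in degree $j$ is right multiplication by a matrix $D_j$ over $\zz\Gamma$. Tensoring with $\Lambda$ gives a complex of free left $\Lambda$-modules, which by hypothesis is exact in degrees less than $r$. It therefore has a chain contraction in these degrees. Lifting the contraction to $R$, we obtain matrices $M_0,\dots,M_{r-1}$ over $R$ such that all entries of
$$
E_j=1-M_jD_{j+1}-D_jM_{j-1}\qquad(0\le j<r)
$$
lie in $I$. For $j=0$ the last term is omitted. Write each of these finitely many entries as a finite sum of products $xyz$, with $x,z\in R$ and $y$ of the form \eqref{e:relators}. Let $\Sigma$ be a nonempty finite set of elements of infinite order containing every $\gamma$ that occurs in one of the factors $y$. Such a set exists: if $\Gamma$ had no element of infinite order, the trivial module $\zz$ would be generic, although $H_0(\Gamma,\zz)\neq0$. The constants $C_1$ and $C_2$ below depend only on these choices.

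Now let $\Gamma'$, $N$ and $c$ be as in the statement, and put $T=\lceil N/c\rceil$. The action on $\Gamma'\backslash\Gamma$ represents each element of $\Gamma$ by an $N\times N$ permutation matrix. We extend this representation to $R$. Given $\gamma$ of infinite order, cut each of its cycles into as few segments of length at most $T$ as possible. Let $\gamma_0$ be the matrix of $\gamma$ with the entry leaving the last point of each segment replaced by zero. Then $\gamma_0^T=0$, and we represent $u_\gamma$ by the integer matrix
$$(1-\gamma_0)^{-1}=1+\gamma_0+\dots+\gamma_0^{T-1},$$
whose operator norm is at most $T$. The elements \eqref{e:relators} are then represented by $u_\gamma(\gamma-\gamma_0)$ and $(\gamma-\gamma_0)u_\gamma$. For $\gamma\in\Sigma$ there are at most $c+N/T\le2c$ segments, so these two matrices have rank at most $2c$.

From now on we regard $D_j$, $M_j$ and $E_j$ as integer matrices by means of this representation. By Shapiro's lemma, the $D_j$ form a chain complex computing $H_*(\Gamma',\zz)$. Fix $j<r$ and write $E=E_j$. The entries of $E_j$ were fixed expressions in $R$, so the previous paragraph gives
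\begin{equation}\label{e:small}
\rank E\le C_1c\qquad\text{and}\qquad\|D_{j+1}E\|\le(2T)^{C_2}.
\end{equation}

If $z$ is a $j$-cycle, with coefficients in $\zz$ or in $\ff$, then $zE=z-zM_jD_{j+1}$ is a cycle homologous to $z$. So every homology class is represented in the image of $E$. The rank of an integer matrix over $\ff$ is at most its rank over $\qq$, and hence $b_j(\Gamma',\ff)\le C_1c$.

For the torsion, let $B$ be the group of integral $j$-boundaries, and let $\hat B$ be the group of integral $j$-chains having a nonzero multiple in $B$. Then $\hat B$ consists of cycles, and $H_j(\Gamma',\zz)_{\tors}=\hat B/B$. Since $zE\equiv z\bmod B$ for $z\in\hat B$, we have $BE\subset B$ and $\hat BE\subset\hat B$, and the inclusion induces a surjection
$$\hat BE/BE\longrightarrow\hat B/B.$$
The lattice $\hat BE$ has some rank $s\le C_1c$. It consists of integer vectors, so its covolume in its real span is at least $1$. The finite index sublattice $BE$ is generated by the rows of $D_{j+1}E$. Choose $s$ linearly independent rows. By Hadamard's inequality and \eqref{e:small}, they generate a lattice of covolume at most $(2T)^{C_2s}$. Therefore
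$$\log|\hat B/B|\le\log[\hat BE:BE]\le C_1C_2\,c\log(2T),$$
which gives the second bound, as $T\le1+N/c$.

Finally, let $(\Gamma_n)$ be a Farber sequence, and fix $\gamma\in\Sigma$ and an integer $e\ge1$. A point on a cycle of $\gamma$ of length at most $e$ is fixed by one of the nontrivial elements $\gamma,\dots,\gamma^e$, so there are $o(N)$ such cycles. There are at most $N/e$ longer ones. As $e$ is arbitrary, $c/N\to0$, and then $(c/N)\log(2+N/c)\to0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:arithmetic}]
There is nothing to prove if $r=0$. The group $\Gamma$ is of type $FP_\infty$ by Borel and Serre \cite{bs}, so Theorem \ref{t:bound} applies by Lemma \ref{l:toral}.
\end{proof}

\subsection{Vanishing of growth for lattices}

It remains to choose the field $K$. By the \emph{type} of a parabolic subgroup we mean the set of nodes of the Dynkin diagram that do not belong to its Levi factor. The rank of a semisimple group over a field is the number of Galois orbits in the type of a minimal parabolic subgroup over that field \cite{tits}. In $D_\ell$, we number the nodes so that the two spin nodes are $\alpha_{\ell-1}$ and $\alpha_\ell$. We use the following three results.

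\begin{itemize}
\item A semisimple group over a number field is quasi-split at all but finitely many places \cite[Chapter 6]{pr}.
\item (Kneser) The first Galois cohomology of a simply connected semisimple group over a $p$-adic field is trivial \cite[Chapter 6]{pr}.
\item (Harder) The variety of parabolic subgroups of a given Galois invariant type in a semisimple group over a number field has a rational point if it has a point over every completion \cite{harder, borovoi}.
\end{itemize}

\begin{Lemma}\label{l:field}
Let $\bG$ be an absolutely simple adjoint group over a number field $k$, let $v_0$ be a place of $k$, and let $J_0$ be the type of a minimal parabolic $k_{v_0}$-subgroup. Suppose that either
\begin{enumerate}
\item[(a)] $\bG$ has type $B_\ell$, $C_\ell$, $G_2$, $F_4$, $E_7$ or $E_8$, and $J=J_0$, or
\item[(b)] $\bG$ has type $D_\ell$ with $\ell\ge5$, and $J=J_0\cap\{\alpha_1,\dots,\alpha_{\ell-2}\}$.
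\end{enumerate}
Then there is a quadratic extension $K/k$, split at $v_0$, with $\rank_K\bG\ge|J|$.
\end{Lemma}

\begin{proof}
Every symmetry of the diagram fixes each node of $J$. So the variety $\mathcal X$ of parabolic subgroups of type $J$ is defined over $k$, and $\mathcal X(K)\ne\emptyset$ implies $\rank_K\bG\ge|J|$.

Let $\mathcal B$ be the set of places $v$ with $\mathcal X(k_v)=\emptyset$. It contains neither $v_0$ nor any place where $\bG$ is quasi-split. In particular, it is finite and contains no complex place. By weak approximation, there is an $a\in k^\times$ which is a square in $k_{v_0}$, and which is a non-square at every place of $\mathcal B$ and at one further finite place. Put $K=k(\sqrt a)$. By Harder's theorem, it is enough to show that $\mathcal X(K_w)\ne\emptyset$ when $w$ lies above a place $v\in\mathcal B$. For such $w$, the extension $K_w/k_v$ is quadratic. If $v$ is real, then $K_w=\cc$ and we are done. So assume that $v$ is finite. Restriction to $K_w$ multiplies local invariants by two, and so it kills the $2$-torsion in the Brauer group of $k_v$.

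In case (a), the group $\bG$ is obtained from the split adjoint group $\bG_s$ by twisting with a class in $H^1(k_v,\bG_s)$. The center $Z$ of the simply connected cover of $\bG_s$ is trivial or $\mu_2$. Thus the image of this class in $H^2(k_v,Z)$ dies over $K_w$. Over $K_w$ the class therefore lifts to the simply connected cover, and it is trivial by Kneser's theorem. So $\bG$ splits over $K_w$.

In case (b), $\bG$ is the adjoint group of a central simple algebra of degree $2\ell$ with an orthogonal involution \cite[\S26]{kmrt}. This algebra has order at most two in the Brauer group, so it splits over $K_w$. Over $K_w$, then, $\bG$ is the adjoint orthogonal group of a quadratic form of dimension $2\ell$. Every form of dimension at least five over a $p$-adic field is isotropic, so this form has Witt index at least $\ell-2$. The stabilizer of a flag of totally isotropic subspaces whose dimensions are the indices of the nodes in $J$ is a point of $\mathcal X(K_w)$.
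\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Margulis's arithmeticity theorem \cite[Chapter IX]{margulis}, there are a number field $k$, a place $v_0$ with $k_{v_0}\cong k_0$, and a $k$-form of $\bG$ such that $\Gamma$ is commensurable with $\bG(\OO_S)$. Here $S$ consists of $v_0$ and the archimedean places. In particular, $\Gamma$ is of type $FP_\infty$, and it has an $S$-arithmetic normal subgroup $\Gamma_0$ of finite index.

We apply Lemma \ref{l:field}. For a quadratic form of Witt index $r\le\ell-2$ we have $J_0=\{\alpha_1,\dots,\alpha_r\}$. So $J=J_0$ and $|J|=r$ for all the groups in the theorem. We obtain a quadratic extension $K$, split at $v_0\in S$, with $\rank_K\bG\ge r$. Let $V$ be a generic $\zz\Gamma$-module. It is also generic for $\Gamma_0$, so Lemma \ref{l:toral} gives $H_j(\Gamma_0,V)=0$ for $j<r$. By the Hochschild--Serre spectral sequence, the same holds for $\Gamma$. Part (1) now follows from Theorem \ref{t:bound}.

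In part (2), the lattice $\Gamma$ is cocompact, as is every lattice in a $p$-adic Lie group. It acts freely on the Bruhat--Tits building, which is contractible and has dimension $r$. Hence $H_j(\Gamma_n,\zz)$ is zero for $j>r$ and torsion-free for $j=r$. Moreover,
$$\sum_{j=0}^r(-1)^jb_j(\Gamma_n,\ff)=[\Gamma:\Gamma_n]\,\chi(\Gamma).$$
Dividing by the index and using part (1), we get $\beta_r(\ff)=(-1)^r\chi(\Gamma)=|\chi(\Gamma)|$.
\end{proof}

\begin{Remark}
For any adjoint group of type $D_\ell$ with $\ell\ge5$ and $k_0$-rank $r\ge2$, Lemma \ref{l:field} gives $|J|\ge r-2$. So the same proof shows that all of its lattices have no growth below degree $r-2$. In the other direction, the range in Theorem \ref{t:main} cannot be enlarged over $p$-adic fields, since there $\chi(\Gamma)\ne0$ \cite{serre}.
\end{Remark}

\begin{Remark}
Theorem \ref{t:bound} gives a rate for the principal congruence subgroups of $\bG(\OO_S)$. Let the level be an integer $a\ge2$ prime to $S$, let $N$ be the index, and let $\gamma\in\Sigma$ have order $e$ modulo $a$. A nonzero entry $x$ of $\gamma^e-1$ lies in $a\OO_S$, so $\prod_{v\in S}|x|_v\ge a$ for the normalized absolute values. This product is at most exponential in $e$, while $N$ is at most polynomial in $a$. Hence $c=O(N/\log N)$. In the degrees covered by Theorem \ref{t:arithmetic}, the Betti numbers over all fields are therefore $O(N/\log N)$, and the logarithm of the order of the torsion is $O(N\log\log N/\log N)$.
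\end{Remark}

\end{document}
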